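# Weak cosmic censorship for a self-gravitating scalar field with Hölder continuous data

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The weak cosmic censorship conjecture asserts that initial data whose collapse produces a singularity visible from infinity are exceptional. Its content depends on the space in which the data may vary. For the spherically symmetric self-gravitating scalar field it has been established only in the scale-invariant topology of total variation. In this paper we establish it in Hölder topologies of small exponent, and show that there it holds on an open and dense set.

The model is described by a 2-dimensional quotient space-time $\mathcal Q$, bounded by the center $\Gamma$ and carrying a metric $g$, an area radius $r$ and a wave function $\phi$. The corresponding 4-dimensional fields satisfy

$$R_{\mu\nu}=2\partial_\mu\phi\,\partial_\nu\phi,\qquad \Box\phi=0. \tag{1.1}$$

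The mass $m$ is given by $1-2m/r=g^{ab}\partial_ar\,\partial_br$. The initial datum is the function $f=d(r\phi)/dr$ on a future light cone with vertex on $\Gamma$.

In [1], building on [2]–[5], Christodoulou studied the set $\mathcal E$ of data which form a first singularity from which no apparent horizon issues. He proved that $\mathcal E$ has codimension at least two among data of bounded variation: through each point of $\mathcal E$ passes a plane containing no other point of $\mathcal E$, and these planes are disjoint. The perturbations are amplified by the blueshift along the past light cone of the singularity. The argument uses only that this blueshift is unbounded, and so yields no fixed modulus of continuity for the perturbations.

Another proof was given in [8]. Nonspherical perturbations were treated in [9] and [10], and charged fields in [11]. In [12] Li treated interior perturbations, and observed that the singular solutions without trapped spheres arise from a set of first category among absolutely continuous data.

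In stronger topologies only particular solutions have been analyzed. The naked singularities of [6] depend on a parameter $q\in(0,1/3)$, and their data are Hölder continuous with exponent $q/(1-q)$. They are unstable at smaller exponents [12], in agreement with the linear analysis of [13]. For small $q$, a stability theorem in a localized Hölder space of exponent $q/(1-q)$ is given in [14], where the conjecture for ordinary Hölder classes is listed as open. In $2+1$ dimensions the analogous conjecture is known at arbitrary finite regularity [15].

We work in the space $X^\alpha$ obtained by completing the smooth, compactly supported functions on $[0,\infty)$ in the norm

$$\|f\|_\alpha=\sup_{R\ge0}\,(1+R)^2\Big\{|f(R)|+(1+R)^\alpha[f]_{\alpha;[R,2R+1]}\Big\},$$

where $[f]_{\alpha;I}$ is the Hölder seminorm on $I$. Thus $r\phi$ is initially of class $C^{1,\alpha}$, and $[f]_{\alpha;I}\to0$ as $I$ shrinks to a point. Our main result, Theorem 7.1, is the following.

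*There is an absolute constant $\alpha_0>0$ such that, for $0<\alpha<\alpha_0$, the data which form either no singularity or a black hole are open and dense in $X^\alpha$. Moreover $\mathcal E$ is of first category and has infinite codimension in the sense of [1].*

The main step is to show that every first singularity has a blueshift growing like a power of $1/r$, at least along a sequence of times (Theorem 4.2). For small $\alpha$ the power we obtain is optimal. This rests on a universal bound, $2m/r\le199/200$, in the causal past of the regular center (Theorem 3.1).

The same estimates show that *smooth data can form naked singularities*: every nonzero smooth, compactly supported $f$ has a multiple whose future null infinity is incomplete (Theorem 5.1). This was predicted by Choptuik's computations [16] and is stated as an open problem in [14]. The closest earlier results are the computer-assisted construction [17] of a discretely self-similar solution in a region containing the past light cone of its singularity, and the locally naked threshold solutions of [18] in $2+1$ dimensions. The stability of large regular solutions, which is part of Theorem 5.1, was known under a scattering assumption [19].

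We do not prove that naked singularities are exceptional in the $C^\infty$ topology, nor for all $\alpha<1$. The constant $\alpha_0$ is effective but extremely small. Nor do we treat the full Hölder space, in which smooth functions are not dense.

We use null coordinates $u,v$, constant on outgoing and incoming curves respectively. The initial cone is $u=0$, we have $v=r$ on it, and $\Gamma$ is $u=v$. We write

$$\lambda=\partial_vr,\qquad \nu=-\partial_ur,\qquad g=-4k\nu\,du\,dv,\qquad 1-\frac{2m}{r}=\frac\lambda k, \tag{1.2}$$

with $k,\nu>0$. (The letters $\lambda,\nu$ have a different meaning in [1].) The equations are

$$\partial_u(r\lambda)=-k\nu,\qquad \partial_v(r\nu)=k\nu, \tag{1.3a}$$

$$\partial_u(r\partial_v\phi)=-\lambda\,\partial_u\phi,\qquad \partial_v(r\partial_u\phi)=\nu\,\partial_v\phi, \tag{1.3b}$$

$$\partial_uk=-kr(\partial_u\phi)^2/\nu, \tag{1.3c}$$

$$2\partial_vm=r^2(\partial_v\phi)^2/k. \tag{1.3d}$$

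A sphere is *trapped* if $\lambda<0$. The function $r\lambda$ is strictly decreasing in $u$, and $\partial_v(r-2m)\le(k/r)(r-2m)$. So each of the conditions $\lambda\le0$, $\lambda<0$ propagates to the future along both null families.

Where $\lambda>0$ we set

$$\mu=\frac{2m}r,\quad \kappa=\frac1{1-\mu},\quad \theta=\frac{r\partial_v\phi}{\lambda},\quad \zeta=-\frac{r\partial_u\phi}{\nu},\quad h=\phi+\theta,\quad b=\frac{(\kappa-1)\nu}{r}.$$

Then $\partial_v(r\phi)=\lambda h$ and $h(0,v)=f(v)$. Let $D=r\,d/dr$ along outgoing curves, and let a dot denote $-r\,d/dr$ along incoming curves. Equations (1.3) give

$$D\phi=\theta,\qquad D\nu=(\kappa-1)\nu,\qquad 2Dm=r\theta^2/\kappa, \tag{1.4a}$$

$$\dot\phi=-\zeta,\qquad \dot\lambda=-(\kappa-1)\lambda,\qquad 2\dot m=-r\zeta^2/\kappa, \tag{1.4b}$$

$$\dot\kappa=\kappa(\kappa-1-\zeta^2),\qquad \dot\theta=(\kappa-1)\theta+\zeta. \tag{1.4c}$$

Hence $m\ge0$, the functions $m,\nu$ are nondecreasing in $v$, and $m,\lambda$ are nonincreasing in $u$. In particular $\lambda\le1$ and $r\le v-u$. We also have

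$$\partial_u\lambda=-b\lambda,\qquad \partial_uh=b\theta,\qquad \partial_u\partial_v(r\phi)=-b\lambda\phi. \tag{1.5}$$

If a star marks values on a second incoming curve at the same $u$, it follows that

$$\partial_u\{\lambda(h-h_*)\}=\lambda\{(b-b_*)\theta_*-b(\phi-\phi_*)\}. \tag{1.6}$$

Finally, along outgoing curves,

$$\theta^2=h^2-\frac{d}{dr}(r\phi^2). \tag{1.7}$$

So the total initial mass $M$ satisfies $2M\le\int f^2\le\|f\|_\alpha^2$.

From now on $0<\alpha\le1/40$ and $f\in X^\alpha$. The spaces $X^\alpha$ decrease as $\alpha$ increases, so this includes all smoother data.

## 2. Solutions of Hölder class

An element of $X^\alpha$ need not have bounded variation, so we supply the local theory. Let $J(u,v)$ be the set of $(u',v')$ with $0\le u'\le u$ and $u'\le v'\le v$.

A *development* of $f$ is a solution of (1.3) on a relatively open set $\mathcal Q\subset\{0\le u\le v\}$ which contains the initial cone and contains $J(p)$ for each $p\in\mathcal Q$. We require that:

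- $r$ is $C^1$, and $k,\nu$ are continuous and positive;
- off $\Gamma$, $r$ is positive and $\phi$ is $C^1$;
- $r$, $m$ and $r\phi$ vanish on $\Gamma$;
- near $\Gamma$, $h$ is continuous and locally uniformly $\alpha$-Hölder in $v$.

Let $\bar F=r^{-1}\int_u^vF\lambda\,dv'$. As in [2], integration from $\Gamma$ gives, where $\lambda>0$,

$$r=\int_u^v\lambda\,dv',\quad \phi=\bar h,\quad \kappa=\frac G{\bar G},\quad \nu=\lambda(u,u)\bar G,\qquad G:=\exp\int_u^v\frac{\theta^2\lambda}{r}dv'. \tag{2.1}$$

Suppose that $c\le\lambda\le1$ and $|\theta|\le Nr^\alpha$ on a bounded outgoing segment issuing from $\Gamma$. With $x=v-u$, formulas (2.1) alone imply

$$0\le b\le CN^2x^{2\alpha-1},\qquad |\partial_vb|\le CN^2x^{2\alpha-2},\qquad |\partial_v\phi|\le CNx^{\alpha-1}. \tag{2.2a}$$

Here $C$ depends on $\alpha$, $c$ and upper bounds for $N$ and $x$. For $v_*<v$ and $x_*=v_*-u$ we deduce

$$|\phi-\phi_*|\le CN(v-v_*)^\alpha,\qquad |b-b_*|\le CN^2x_*^{\alpha-1}(v-v_*)^\alpha. \tag{2.2b}$$

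LEMMA 1. *If $\lambda\ge c$ and $|\theta|\le Nr^\alpha$ on $J(u_1,v_1)\subset\mathcal Q$, then $[h(u_1,\cdot)]_{\alpha;[u_1,v_1]}$ is bounded in terms of $\alpha,c,N,\|f\|_\alpha$ and an upper bound for $v_1$.*

*Proof.* By (2.2), the right side of (1.6) is at most $Cx_*^{2\alpha-1}(v-v_*)^\alpha$ in absolute value. This is integrable in $u$. ∎

LEMMA 2. *Let continuous $\lambda,h$ be prescribed on $\{u_1\}\times[u_1,u_1+d]$, with $c\le\lambda\le1$ and $[h]_\alpha\le N$. If $d$ is small in terms of $\alpha,c,N$, there is a unique solution on the triangle $u_1\le u\le v\le u_1+d$. It satisfies $\lambda\ge c/2$ and $|\theta|\le CNr^\alpha$, and it depends continuously on such data in the uniform norm.*

*Proof.* Relabel the null curves, rescale, and subtract a constant from $\phi$. We may then suppose that $u_1=0$, $d=1$, and that initially $\lambda=1$ and $|h|,[h]_\alpha\le\varepsilon$, with $\varepsilon$ small.

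Consider the continuous pairs $(\lambda,h)$ with $1/2\le\lambda\le1$ and $|h|,[h(u,\cdot)]_\alpha\le2\varepsilon$. They form a complete space in the uniform metric. Define $\theta=h-\bar h$ and $b$ through (2.1), and map $(\lambda,h)$ to

$$\Big(\exp\Big(-\int_0^ub\,du'\Big),\ \ h(0,v)+\int_0^ub\theta\,du'\Big).$$

By (2.2), $b\le C\varepsilon^2x^{2\alpha-1}$ and $|b\theta-b_*\theta_*|\le C\varepsilon^3x_*^{2\alpha-1}(v-v_*)^\alpha$, so the space is mapped into itself. For two pairs at distance $\Delta$, the functions $\theta$, $G$, $b$ differ by at most $C\Delta$, $C\varepsilon x^\alpha\Delta$, $C\varepsilon x^{\alpha-1}\Delta$ respectively. The map is therefore a contraction, which gives existence and continuous dependence. Applied on small triangles it also gives uniqueness.

The fixed point satisfies (1.3a), (1.3b) and (1.3d) by differentiation. Equation (1.3c) amounts to the vanishing of $Z=2\partial_um+\nu\zeta^2/\kappa$. The other equations give $DZ=-\theta^2Z$, and (2.1) gives $Z=O(x^{2\alpha})$. Hence $Z=0$. ∎

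Away from $\Gamma$, equations (1.3a)–(1.3c) and $\partial_ur=-\nu$ form a semilinear system in characteristic form. Picard iteration solves it on small rectangles, uniquely and with continuous dependence in the uniform norm, and the constraint (1.3d) is propagated. Piecing together triangles and rectangles gives a unique maximal development, denoted henceforth by $\mathcal Q$.

We also obtain *Cauchy stability*: a point $p\in\mathcal Q$ belongs to the developments of all data near $f$ in $X^\alpha$, and $r,\lambda,k$ depend continuously on the data, uniformly on $J(p)$. Indeed, $J(p)$ is covered by finitely many triangles and rectangles, and Lemma 1 provides the Hölder bound at the base of each triangle.

We define

$$a=\sup\{u:(u,u)\in\mathcal Q\},\qquad \hat a=\inf\{v:\ (u,v)\text{ is trapped for some }u\}.$$

Then $u<a$ on $\mathcal Q$. If $a<\infty$, the point $O=(a,a)$ is the *first singularity*. On a curve $v<a$ the function $r\lambda$ decreases to zero, so $\lambda>0$ there and $a\le\hat a$.

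LEMMA 3. (i) *If $u<a$ and $\lambda\ge0$ on $\mathcal Q\cap J(u,v)$, then $(u,v)\in\mathcal Q$. In particular $J(O)\setminus O\subset\mathcal Q$, and the points with $u<a$, $v<\hat a$ belong to $\mathcal Q$ and have $\lambda>0$.*

(ii) *If $a<\infty$, there are no $c,N>0$ such that $\lambda\ge c$ and $|\theta|\le Nr^\alpha$ on $J(O)\setminus O$.*

*Proof.* (i) This is the usual extension argument away from the center (cf. [5], [20]). If the claim fails, let $p$ minimize $u'+v'$ on $J(u,v)\setminus\mathcal Q$. Then $p\notin\Gamma$, and since $\lambda\ge0$, $r$ is bounded below on a small rectangle with future vertex $p$. There $k$ is bounded by (1.3c). Then $\log\nu$ and $\lambda$ are bounded by (1.3a), the derivatives of $\phi$ by the linear system (1.3b), and $\log k$ by (1.3c). Local existence extends the solution to $p$, a contradiction.

(ii) Suppose such bounds hold. For each $u_1<a$ they hold with $c/2$ and $2N$ on $J(u_1,a+\delta)$, for some $\delta\in(0,a-u_1)$. Lemma 1 bounds the Hölder seminorm at $u=u_1$ independently of $u_1$. For $u_1$ close to $a$, Lemma 2 then extends the solution beyond $O$, a contradiction. ∎

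Bounds as in (ii) do hold on $J(v,v)$ for every $v<a$. It follows that *every datum which agrees with $f$ on $[0,a]$ has the same value of $a$*, and the same solution on $J(O)\setminus O$.

We distinguish three sets of data:

$$\mathcal D=\{a=\infty\},\qquad \mathcal T=\{\hat a<\infty\},\qquad \mathcal E=\{a<\hat a\}.$$

A datum outside $\mathcal D\cup\mathcal T$ belongs to $\mathcal E$.

If $a=\hat a<\infty$, trapped spheres accumulate at $O$. Moreover every curve $v>a$ then leaves $\mathcal Q$ before $u=a$. Otherwise $r^2(u,v)=r^2(u,a)+2\int_a^vr\lambda\,dv'$ would have a negative limit as $u\to a$, by monotone convergence. So the apparent horizon and the noncentral singular boundary both issue from $O$. This is the conclusion of [1, Theorem 2.1], and $\mathcal E$ is the set of singular data for which it fails.

## 3. The mass ratio theorem

The following lemma is a form of Christodoulou's criterion for the formation of trapped spheres [4]. Subscripts $1,2$ denote values on $v=v_1,v_2$.

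LEMMA 4. *Let $v_1<v_2$ and $v_1\le a$. Suppose that the points with $u<v_1$, $v_1\le v\le v_2$ lie in $\mathcal Q$ and have $\lambda>0$. Then for each $u<v_1$, with $d=r_2-r_1$,*

$$m_2-m_1\le d\log(er_2/d).$$

*Proof.* Fix $u$ and the corresponding $d$. Since $2m_2<r_2$, we may assume $r_2>2d$. By (1.4),

$$(\lambda\theta^2/\kappa)^{\displaystyle\cdot}=\frac\lambda\kappa\big\{(1+\theta\zeta)^2-1\big\}\ge-\lambda,$$

that is, $2\partial_u\partial_vm\ge-\lambda\nu/r$. At later times $r_2-r_1\le d$, and $r_1\to0$. So $r_2$ reaches the value $2d$, and then $m_2-m_1\le d$. Until then $r_1\ge r_2/2$ and $\nu\le\nu_2$, so that $\partial_u(m_2-m_1)\ge-d\nu_2/r_2=d\,\partial_u\log r_2$. Integration gives the result. ∎

THEOREM 3.1. *At all points of $\mathcal Q$ with $v\le a$ we have $\lambda>0$ and*

$$\kappa\le K:=200.$$

*Proof.* By continuity of $\lambda/k$ it suffices to consider a compact triangle $J(v',v')$ with $v'<a$. There $\kappa$ is continuous, and it equals $1$ on $\Gamma$. Let its maximum $e^y>1$ be attained at $(u_1,v_2)$, and rescale so that $r=1$ at this point.

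Put $s=1/100$ and define $v_1$ by $r(u_1,v_1)=1-s$. Relabel the incoming curves so that $\lambda=1$ at $u=u_1$. By (2.1), $\bar G(u_1,v_2)\ge sG(u_1,v_1)$, whence

$$y\le\log\frac1s+\frac1{1-s}\int_{v_1}^{v_2}\theta^2(u_1,v)\,dv. \tag{3.1}$$

We estimate the integral by following the incoming curves to the future. Define $u_2$ by $r(u_2,v_1)=s$. Then $s\le r(u_2,v)\le2s$ on $[v_1,v_2]$. On each curve the parameter $t=-\log r$ therefore increases by at most $\log(1/s)$ between $u_1$ and $u_2$. By (1.4b) and (1.4c),

$$(\lambda\theta)^{\displaystyle\cdot}=\lambda\zeta,\qquad \{\lambda(1+\log\kappa)\}^{\displaystyle\cdot}\le-\lambda\zeta^2.$$

The second relation gives $\int\lambda\zeta^2dt\le1+y$. The first then gives, by the Schwarz inequality,

$$\theta^2(u_1,v)\le2(\lambda\theta)^2(u_2,v)+2(1+y)\log\frac1s. \tag{3.2}$$

Since $k$ is nonincreasing in $u$, (1.3a) yields

$$r(u_1,v)\ge\int_{u_1}^{u_2}k\nu\,du\ge k(u_2,v)\{r(u_1,v)-r(u_2,v)\},$$

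so $k(u_2,v)\le2$. By (1.3d), $(\lambda\theta)^2=2k\partial_vm$. Therefore

$$\int_{v_1}^{v_2}(\lambda\theta)^2(u_2,v)\,dv\le4m(u_2,v_2)\le4s. \tag{3.3}$$

Combining (3.1)–(3.3),

$$y\le\log100+\frac{8+2(1+y)\log100}{99}.$$

This gives $y<5.28<\log200$. ∎

From here on $C$ denotes absolute constants, independent of the data and of $\alpha$. We record a consequence of the mass equations in (1.4) and the Schwarz inequality. Along a null segment of either family on which $\kappa\le2K$ and $2m\le A$,

$$\int|d\phi|\le CA^{1/2}\Big(\int\frac{|dr|}{r^2}\Big)^{1/2}. \tag{3.4}$$

## 4. The blueshift theorem

Fix an incoming curve $v=v_0\le a$, and denote values on it by a subscript $0$. We use $t=\log(v_0/r_0)\in[0,\infty)$ in place of $u$. As in [1], the blueshift is measured by

$$\gamma(t)=-\log\lambda_0(t)=\int_0^t(\kappa_0-1)\,dt'.$$

Since $m_0$ is nonincreasing, so is $e^{-t}\mu_0(t)$.

We first compare neighboring incoming curves. Let $I$ be either $[v_0-\delta,v_0]$ or, when $v_0=a$ and $a+\delta<\hat a$, the interval $[a,a+\delta]$. Lemma 4 applies in both cases. The relative width of the strip $v\in I$ will be comparable to

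$$\sigma(t)=\frac{\delta\lambda_0}{r_0}=\frac\delta{v_0}e^{t-\gamma(t)}.$$

LEMMA 5. *There is an absolute constant $\sigma_0\in(0,1/4]$ such that, if*

$$\sigma(t)\le\sigma_0e^{-(T-t)/2}\quad\text{on }[0,T], \tag{4.1}$$

*then $\kappa\le2K$ and $1/2\le\lambda/\lambda_0\le2$ on $[0,T]\times I$.*

*Suppose also that $\mu\le Ae^{(T-t)/20}$ on $[0,T]\times I$, and let $|\theta(T,\cdot)|$ attain its minimum $\Theta$ over $I$ at $v_*$. Then for $v\in I$ we have $|\phi-\phi_*|(T,v)\le CA^{1/2}$ and*

$$\big|\{\lambda(h-h_*)\}(T,v)-f(v)+f(v_*)\big|\le CA^{1/2}(A^{1/2}+\Theta)\,S, \tag{4.2a}$$

*where*

$$S=\int_0^Te^{-\gamma(t)}\sigma(t)^{1/4}e^{(T-t)/20}dt. \tag{4.2b}$$

*Proof.* As long as $1/2\le\lambda/\lambda_0\le2$, the radial width of the strip lies between $\sigma r_0/2$ and $2\sigma r_0$. Lemma 4 then gives $|\mu-\mu_0|\le C\sigma^{1/2}$. By Theorem 3.1 this implies $\kappa\le2K$ if $\sigma_0$ is small, and by (1.4a) also $|\log(\nu/\nu_0)|\le C\sigma$.

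With $t$ as time, the coefficient $b$ in (1.5) and (1.6) becomes $B=(\kappa-1)\nu r_0/(\nu_0r)$. It satisfies

$$0\le B\le C\mu,\qquad |B-B_0|\le C\sigma^{1/2}. \tag{4.3}$$

Hence $|\log(\lambda/\lambda_0)|\le C\sigma_0^{1/2}$ by (4.1). For small $\sigma_0$ the first assertion follows by continuity.

Write $A_t=Ae^{(T-t)/20}$. From (4.3), (3.4) and $\mu<1$,

$$B\le CA_t^{1/2},\qquad |B-B_*|\le CA_t^{1/2}\sigma^{1/4},\qquad |\phi-\phi_*|\le CA_t^{1/2}\sigma^{1/2}.$$

Along $v=v_*$ we have $d(\lambda\theta)=-\lambda\,d\phi$, with $\lambda$ nonincreasing. So $|\theta_*(t)|$ is at most $\Theta$ plus the variation of $\phi_*$ on $[t,T]$. By (3.4), the variation on $[t',t'+1]\cap[0,T]$ is at most $CA_{t'}^{1/2}$. Summing a geometric series gives $|\theta_*(t)|\le\Theta+CA_t^{1/2}$. We insert these bounds in (1.6) and integrate. ∎

Smallness of $\mu_0$ does not exclude a strong field at radii comparable to $m_0$. The next lemma shows that such a core loses its mass unless it is fed from outside. It is a quantitative relative of the theorem in [3] that mass which is not radiated away forms a black hole. Put

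$$s_1=\frac{\sigma_0}{2e^2},\qquad L=\log\frac4{s_1}.$$

LEMMA 6. *There is an absolute constant $c_1>0$ with the following property. Let $H$ be the oscillation of $h(T,\cdot)$ over $(1-s_1)r_0\le r\le r_0$. If $0<A\le c_1$, $\mu_0(T)\le A$ and $H^2\le c_1A$, then*

$$\mu_0(T+L)\le e^{-L}A.$$

*Proof.* Rescale so that $r_0(T)=1$, and use $\tau=1-r_0$ in place of $u$. Then $\nu_0=1$, and $T$, $T+L$ correspond to $\tau=0$, $\tau=1-s_1/4$. We work in $\tau\ge0$, $v\le v_0$, where $2m\le A$ and $\kappa-1\le KA/r$. Set

$$\eta=\tfrac12e^{-2L},\qquad \rho=A^{2/3},\qquad Y(r)=e^{KA/r},\qquad \Psi=r\phi.$$

A number $\varepsilon\in(0,\eta)$ will be fixed at the end, and $c_1\le1$ is taken small in terms of $\varepsilon$. The constants $C$ depend on neither. Note that $Y\le C$ for $r\ge\eta A$.

*Step 1. Preliminary bounds.* Call the segment $\tau=0$, $1-s_1\le r\le1$ the *window*. It contains a point where $\theta^2\le KA/s_1$. Add a constant to $\phi$ so that $h=0$ at that point; then $|h|\le H$ on the window. Any other point is reached from this one by moving along $\tau=0$, then along $v=v_0$, then along an outgoing curve. So (3.4) gives

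$$|\phi|\le C(A/r)^{1/2}. \tag{4.4}$$

Along an incoming curve, $\lambda$ decreases by a factor at most $Y(r)$ before the radius $r$ is reached. By (1.5), on a curve issuing from the window,

$$|h|\le Y(r)\Big\{H+KA\int_r^1\frac{|\phi|}{r'^2}dr'\Big\}, \tag{4.5}$$

the integral being taken along the past of the curve.

By (1.4a), $1/Y\le\nu\le1$. So an incoming curve falls from a radius $r\le1$ to the radius $\varepsilon A$ in a time at most

$$\int_{\varepsilon A}^rY\,dr'\le r+C_\varepsilon A\log(1/A)<r+\rho. \tag{4.6}$$

We may assume $4\rho\le s_1/4$. Then every point with $\tau\ge1-s_1/2$ and $r\ge\varepsilon A$ lies on a curve issuing from the window.

*Step 2. An interval with little radiation.* Since $\int\zeta_0^2d\tau\le KA$, there is an interval $[\tau_1,\tau_2]\subset[1-s_1/2,1-s_1/4]$ of length $2\rho$ on which $\int\zeta_0^2d\tau\le CA\rho$. Define $v_1,v_2$ by $r(\tau_1,v_1)=\rho$ and $r(\tau_1,v_2)=4\rho$. Then $r\ge2\rho$ on $v=v_2$ up to $\tau_2$.

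For $\tau\in[\tau_1,\tau_2]$ and $r\ge\rho$ we have

$$|h|\le CA^{1/2},\qquad |\partial_\tau\Psi|\le|\zeta_0|+CA^{1/2}.$$

The first bound follows from (4.4), (4.5) and $(A/\rho)^{3/2}=A^{1/2}$. The second follows in the same way on integrating the last equation of (1.5) inward from $v=v_0$, where $\partial_\tau\Psi=-\phi_0-\zeta_0$. Consequently the function

$$\Psi^0(\tau,v)=\Psi(\tau,v_2)+\Psi(\tau_1,v)-\Psi(\tau_1,v_2)$$

has oscillation at most $C\rho A^{1/2}=CA^{7/6}$ on $[\tau_1,\tau_2]\times[v_1,v_2]$.

*Step 3. Positivity.* Let $\mathcal R$ be the set of space-time points of this rectangle which are off $\Gamma$. By (1.5), on $\mathcal R$,

$$\Psi=\Psi^0+\mathcal V\Psi,\qquad \mathcal VF(\tau,v):=\int_{\tau_1}^\tau\!\int_v^{v_2}\frac{(\kappa-1)\lambda\nu}{r^2}F\,dv'd\tau'.$$

This is a Volterra equation with nonnegative kernel, and $\Psi=\sum_{n\ge0}\mathcal V^n\Psi^0$. So either $\Psi^0$ has a zero in the rectangle, or $|\Psi|\ge|\Psi^0|$ throughout $\mathcal R$.

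By (4.6), the curve $v=v_1$ reaches $r=\varepsilon A$ before $\tau_2$. At that point $|\Psi|\le C\varepsilon^{1/2}A$ by (4.4). In either case, therefore, $\min|\Psi^0|\le C\varepsilon^{1/2}A$. Step 2 then gives $\max|\Psi^0|\le C\varepsilon^{1/2}A$, provided $c_1\le\varepsilon^3$.

With $z=KA/r\ge\kappa-1$ we compute

$$-\partial_\tau\partial_vY=\frac{\lambda\nu}{r^2}\{z^2+2z-(\kappa-1)z\}Y\ge\frac{(\kappa-1)\lambda\nu}{r^2}Y.$$

Also $Y(\tau,v_2)+Y(\tau_1,v)-Y(\tau_1,v_2)\ge1$. Hence $Y\ge1+\mathcal VY$, and so $Y\ge\sum\mathcal V^n1$. We conclude that

$$|\Psi|\le C\varepsilon^{1/2}A\quad\text{on }\mathcal R\cap\{r\ge\eta A\}. \tag{4.7}$$

*Step 4. The remaining mass.* Consider a point with $\tau=\tau_2$ and $r\ge\eta A$. It has $v>v_1$, and the part of its past incoming curve with radius less than $\rho$ lies in $\mathcal R$. In (4.5) we use (4.7) on this part and (4.4) on the rest, obtaining

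$$|h|\le C\Big\{H+\varepsilon^{1/2}\frac{A^2}{r^2}+\Big(\frac A{\max(r,\rho)}\Big)^{3/2}\Big\}.$$

At $r=\eta A$ we have $2m\le\eta A$ and, by (4.7), $r\phi^2\le C\varepsilon A$. So (1.4a) and (1.7) give

$$2m_0(\tau_2)\le\eta A+C\varepsilon A+\int_{\eta A}^{r_0}h^2dr\le\eta A+C(H^2+\varepsilon A+A^{5/3}).$$

We choose $\varepsilon$, and then $c_1$, so that the right side is at most $2\eta A=e^{-2L}A$. Since $m_0$ is nonincreasing and $r_0(T+L)=e^{-L}$, the lemma follows. ∎

The two lemmas can be iterated along a single incoming curve.

THEOREM 4.1. *There is an absolute constant $\varepsilon_1\in(0,1]$ with the following property. Let $0<\varepsilon\le\varepsilon_1$, $v_0\le a$, $T_0\ge0$ and $\ell=\frac14v_0e^{\gamma(T_0)-T_0}$. Suppose that*

$$\gamma(T_0)-\gamma(t)\le1+\frac{T_0-t}{20},\qquad \mu_0(t)\le\varepsilon e^{(T_0-t)/20}\qquad\text{on }[0,T_0], \tag{4.8a}$$

$$e^{\gamma(T_0)}\ell^\alpha[f]_{\alpha;[v_0-\ell,v_0]}\le\varepsilon\alpha^{1/2}. \tag{4.8b}$$

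*Then for all $T\ge T_0$,*

$$\gamma(T)\le\gamma(T_0)+1,\qquad \mu_0(T)+\theta_0^2(T)\le C\varepsilon e^{-2\alpha(T-T_0)}.$$

*Proof.* Define

$$A(t)=\varepsilon e^{2L}\big\{e^{-(t-T_0)/20}+\alpha e^{-2\alpha(t-T_0)}\big\}.$$

Since $2\alpha\le1/20$, we have $A(t)\le A(T)e^{(T-t)/20}$ for $t\le T$. We claim that $\mu_0\le A$ at all times. This holds on $[0,T_0+L]$, by (4.8a) and the monotonicity of $e^{-t}\mu_0$. It thus suffices to assume it on $[0,T]$, with $T\ge T_0$, and prove it at $T+L$.

First, $\gamma(T)-\gamma(T_0)\le K\int_{T_0}^\infty A\le C\varepsilon\le1$. Hence

$$\gamma(T)-\gamma(t)\le2+(T-t)/20\quad\text{on }[0,T]. \tag{4.9}$$

Take $I=[v_0-\delta,v_0]$ with $\delta=e^{-2}\sigma_0v_0e^{\gamma(T)-T}$, so that $\delta\le\ell e^{-(T-T_0)}$. By (4.9), condition (4.1) holds. Since $\frac1{20}+\frac1{20}<\frac18$, we also have $S\le Ce^{-\gamma(T)}$.

In the strip $\mu\le2\mu_0$, so Lemma 5 applies with $2A(T)$ in place of $A$. At time $T$ the strip covers $(1-s_1)r_0\le r\le r_0$, whence $\Theta^2\le CA(T)$ by (1.4a). By (4.2a) and (4.8b), the oscillation $H$ of $h(T,\cdot)$ over $I$ satisfies

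$$H\le C\varepsilon\alpha^{1/2}e^{-\alpha(T-T_0)}+CA(T).$$

Therefore $H^2\le C\varepsilon A(T)$, and also $A(T)\le C\varepsilon$. If $\varepsilon_1$ is small, Lemma 6 gives $\mu_0(T+L)\le e^{-L}A(T)\le A(T+L)$, which proves the claim.

Finally, $|\theta_0(T)|\le\Theta+H+|\phi_0-\phi_*|\le CA(T)^{1/2}$. ∎

Now let $a<\infty$ and $v_0=a$, and put $\varepsilon_0=\varepsilon_1/200$. We call $T$ *quiet* if

$$\gamma(T)-\gamma(t)\le\varepsilon_0(T-t)\quad\text{for all }t\in[0,T].$$

THEOREM 4.2. *Along the past light cone of a first singularity one of the following holds.*

*Case 1: $\gamma(t)-\varepsilon_0t$ is bounded below.*

*Case 2: there are quiet times $T_n\to\infty$ with $(1+\alpha)\gamma(T_n)-\alpha T_n\to\infty$.*

*Proof.* If Case 1 fails, there are arbitrarily large $T$ at which $\gamma(t)-\varepsilon_0t$ attains its minimum over $[0,T]$. These times are quiet. For such a $T$ and $1\le t\le T$, the monotonicity of $e^{-t}\mu_0$ gives

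$$\mu_0(t)\le e\{\gamma(t)-\gamma(t-1)\}\le e\varepsilon_0(1+T-t)\le\tfrac12\varepsilon_1e^{(T-t)/20}.$$

If $T$ is large, the last bound holds for $t\le1$ as well, because $\mu_0<1$. By continuity, (4.8a) holds with $T_0=T$ and $\varepsilon=\varepsilon_1$ on all curves $v_0\le a$ close to $a$.

Let $\ell=\frac14ae^{\gamma(T)-T}$. We claim that

$$e^{\gamma(T)}\ell^\alpha[f]_{\alpha;[a-2\ell,a]}\ge\varepsilon_1\alpha^{1/2}. \tag{4.10}$$

Otherwise (4.8b) too would hold for all $v_0$ in an interval $[a-\delta,a]$. Theorem 4.1 would then bound $1/\lambda$ and $r^{-\alpha}\theta$ uniformly on the parts $t\ge T$ of these curves. The rest of $J(O)\setminus O$ is relatively compact in $\mathcal Q$, so this contradicts Lemma 3(ii).

As $T\to\infty$ through quiet times, $\ell\to0$, so the seminorm in (4.10) tends to zero. Hence $e^{\gamma(T)}\ell^\alpha\to\infty$. ∎

For $\alpha<\varepsilon_0$ both cases give

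$$\limsup_{t\to\infty}\Big\{\gamma(t)-\frac\alpha{1+\alpha}t\Big\}=\infty.$$

The slope $\alpha/(1+\alpha)$ cannot be increased. Indeed, the examples of [6] have $\gamma=qt$, and their data, cut off at large $r$, belong to $X^\alpha$ whenever $q>\alpha/(1+\alpha)$.

## 5. The threshold theorem

Normalize the affine parameter of the incoming null geodesics so that $r$ initially decreases at unit rate. The curve labelled $v$ then has affine length

$$\Lambda(v)=\frac1{k(0,v)}\int k\nu\,du.$$

Following [7], future null infinity is *complete* if $\Lambda(v)\to\infty$ as $v\to\infty$. The normalization of [7] differs from ours by a factor lying between two positive constants.

LEMMA 7 (cf. [20]). *If $f\in\mathcal D\cup\mathcal T$, future null infinity is complete.*

*Proof.* We may assume $M>0$. While an incoming curve has $r\ge4M$, it has $m\le M$, $\lambda>0$ and $\kappa\le2$. Therefore $\int\zeta^2|dr|/r\le1$ on that part, and $k\ge k(0,v)/e$ by (1.3c). So it suffices to show that for large $v$ the curve reaches $r=4M$.

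This is clear for $f\in\mathcal D$. Suppose $(u_1,v_1)$ is trapped and $v>\max(v_1,4M)$. Let $u_2$ be the supremum of the $u$ for which $(u,v)\in\mathcal Q$ and $r(u,v)>4M$. The past of such a point contains no trapped sphere, so $u_2\le u_1<a$. By Lemma 3(i), $(u_2,v)\in\mathcal Q$, and thus $r(u_2,v)=4M$. ∎

THEOREM 5.1. (i) *The set $\mathcal D$ is open in $X^\alpha$. For $f\in\mathcal D$ we have $\sup_u\mu(u,v)\to0$ as $v\to\infty$.*

(ii) *Every $f\in\partial\mathcal D$ forms a naked singularity. Precisely, $a<\infty$, $\mathcal Q=\{u<a\}$, $2m/r\le199/200$ everywhere, the curvature $2m/r^3$ is unbounded on $v=a$, and future null infinity is incomplete.*

(iii) *For every nonzero $f\in X^\alpha$, in particular for smooth $f$ of compact support, there is $p_*\in(0,\infty)$ such that $pf\in\mathcal D$ for $0\le p<p_*$ and $p_*f\in\partial\mathcal D$.*

*Proof.* (i) Let $\|f\|_\alpha<N$. On the curve $v=v_0$, with $T_0=0$ and $\ell=v_0/4$,

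$$\mu_0(0)\le N^2/v_0,\qquad \ell^\alpha[f]_{\alpha;[v_0-\ell,v_0]}\le CN/v_0^2.$$

So there is $R=R(N,\alpha)$ such that Theorem 4.1 applies whenever $R\le v_0\le a$, with an $\varepsilon$ which tends to zero as $v_0\to\infty$. This gives the decay of $\mu$, and

$$\lambda\ge1/e,\qquad |\theta|\le C(r/v)^\alpha\qquad\text{for }R\le v\le a. \tag{5.1}$$

By Lemma 3(ii), the case $R<a<\infty$ is impossible. Thus in the ball $\|f\|_\alpha<N$ the set $\mathcal D$ coincides with $\{a>R\}$, which is open by Cauchy stability.

(ii) Choose $N>\|f\|_\alpha$. By (i), $a\le R$. Approximate $f$ by elements of $\mathcal D$, and apply Theorem 3.1 and (5.1) to them. Cauchy stability gives $\mu\le1-1/K$ on $\mathcal Q$, and $\lambda\ge1/e$ for $v\ge R$. By Lemma 3(i), $\mathcal Q=\{u<a\}$.

For $v\ge R+1$ we have $r\ge1/e$, so (1.4a) yields $\nu(u,v)\le e^{2eKM}\nu(u,R+1)$. Since $k\le k(0,v)$, it follows that

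$$\Lambda(v)\le e^{2eKM}(R+1).$$

Finally, Theorem 4.2 gives $\limsup\gamma(t)/t>0$. So $\mu_0$ does not tend to zero, and $2m/r^3$ is unbounded on $v=a$.

(iii) The function $f$ is not constant, so $\theta(0,v_1)\ne0$ for some $v_1$. For the datum $pf$, formula (2.1) gives

$$\frac1{\kappa(0,v_1)}=\frac1{v_1}\int_0^{v_1}\exp\Big(-p^2\int_v^{v_1}\theta^2(0,v')\frac{dv'}{v'}\Big)dv,$$

where $\theta$ is that of $f$. This tends to zero as $p\to\infty$. By Theorem 3.1, $pf\notin\mathcal D$ for large $p$. Since $\mathcal D$ is open and contains $0$, we may take $p_*=\inf\{p>0:pf\notin\mathcal D\}$. ∎

Thus every continuous family of smooth data joining a regular solution to a black hole contains a naked singularity. The theorem makes no assertion about self-similarity, or about amplitudes slightly above $p_*$.

## 6. The instability theorem

We now turn to the exterior of the past light cone of $O$. As in [1], we use the blueshift to show that the absence of trapped spheres constrains the exterior data. Put

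$$\alpha_0=\varepsilon_0/2,\qquad \omega(f;\delta)=\inf_{c\in\mathbb R}\frac1\delta\int_a^{a+\delta}|f(v)-c|\,dv.$$

THEOREM 6.1. *Let $0<\alpha<\alpha_0$, $f\in X^\alpha$ and $a<\infty$. There are positive sequences $\delta_n\to0$ and $e_n\to0$, depending only on $\alpha$ and the restriction of $f$ to $[0,a]$, such that if $f\in\mathcal E$ then*

$$\omega(f;\delta_n)\le e_n\delta_n^\alpha\quad\text{for all large }n. \tag{6.1}$$

*Proof.* Let $v_0=a$ and $a+\delta<\hat a$, and suppose that (4.1) holds for $I=[a,a+\delta]$. Lemma 5 applies with $A=1$.

By Lemma 4, (1.4a) and $\kappa\le2K$, the mean of $\theta^2(T,\cdot)$ over the strip is at most $C\log(1/\sigma(T))$. This holds with respect to $r$, and hence with respect to $v$, because $\lambda$ is comparable to $\lambda_0$. So both $\Theta$ and the mean of $|h-h_*|(T,\cdot)$ are at most $C\log^{1/2}(1/\sigma(T))$. Now (4.2a) gives

$$\omega(f;\delta)\le C\big(e^{-\gamma(T)}+S\big)\log^{1/2}\frac1{\sigma(T)}. \tag{6.2}$$

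The right side is determined by $a,\delta,T$ and $\gamma$. It remains to choose $\delta_n$ and $T$, in terms of $a$ and $\gamma$, so that it is $o(\delta_n^\alpha)$. We use the two cases of Theorem 4.2.

*Case 1.* Take $T=n$ and $\delta_n=ae^{-2n}$. Then $\sigma(t)\le e^{-n}e^{-(n-t)}$, so (4.1) holds for large $n$, and $S\le5e^{-n/4}$. Also $\log(1/\sigma(T))=n+\gamma(n)\le Kn$. The right side of (6.2) is $O(n^{1/2}e^{-\varepsilon_0n})$, which is $o(\delta_n^\alpha)$ because $2\alpha<\varepsilon_0$.

*Case 2.* Take $T=T_n$ and $\delta_n=\sigma_0ae^{\gamma(T_n)-T_n}$, so that $\sigma(T_n)=\sigma_0$. Since $T_n$ is quiet, $\delta_n\to0$, condition (4.1) holds, and $S\le Ce^{-\gamma(T_n)}$. The right side of (6.2), divided by $\delta_n^\alpha$, is at most

$$C(\sigma_0a)^{-\alpha}\exp\{\alpha T_n-(1+\alpha)\gamma(T_n)\},$$

which tends to zero. ∎

## 7. The exceptional set

Let $0<\alpha<\alpha_0$ and $f\in\mathcal E$. Fix the sequences of Theorem 6.1 once and for all for each restriction $f|_{[0,a]}$, passing to subsequences so that $\delta_1\le1$ and $\delta_{n+1}\le\delta_n/2$.

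Fix also a nonzero smooth function $\psi$ supported in $(1/2,1)$, and a map $j:\mathbb N\to\mathbb N$ which takes each value infinitely often. For a bounded real sequence $x$ define

$$w_x(v)=\sum_nx_{j(n)}\,e_n^{1/2}\delta_n^\alpha\,\psi\Big(\frac{v-a}{\delta_n}\Big). \tag{7.1}$$

The terms have disjoint supports and Hölder seminorms tending to zero, so the series converges in $X^\alpha$. It also converges in total variation, since $\sum\delta_n^\alpha<\infty$. The functions $w_x$ form an infinite-dimensional linear space $W$, and they vanish on $[0,a]$. We set $\Pi_f=f+W$. All elements of $\Pi_f$ have the same $a$, the same sequences $\delta_n,e_n$, and the same space $W$.

Restricting the integral in the definition of $\omega$ to $[a+\delta_n/2,a+\delta_n]$ gives

$$\omega(w_x;\delta_n)\ge c_\psi|x_{j(n)}|\,e_n^{1/2}\delta_n^\alpha,\qquad c_\psi=\inf_c\int_{1/2}^1|\psi-c|>0. \tag{7.2}$$

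Suppose that $f+w_x\in\mathcal E$. Since $\omega(\cdot\,;\delta)$ is a seminorm, (6.1) gives $\omega(w_x;\delta_n)\le2e_n\delta_n^\alpha$ for large $n$. By (7.2), $x_{j(n)}\to0$, and therefore $x=0$. So every element of $\Pi_f$ other than $f$ has $\hat a=a<\infty$.

Suppose next that $f,f'\in\mathcal E$ and that $\Pi_f$ and $\Pi_{f'}$ have a common element. Then $f$ and $f'$ have the same $a$ and agree on $[0,a]$, so they determine the same $W$. Hence $f'\in\Pi_f$, which forces $f'=f$.

Each $f\in\mathcal E$ is the limit as $s\to0$ of the data $f+sw_x$, which for $s\ne0$, $x\ne0$ lie in $\mathcal T\setminus\mathcal E$. Since $\mathcal E$ contains the complement of $\mathcal D\cup\mathcal T$, this union is dense. The set $\mathcal T$ is open by Cauchy stability, and $\mathcal D$ is open by Theorem 5.1.

Finally, $\mathcal E$ is the union, over rational numbers $p<p'$, of the sets $\{a\le p,\ \hat a\ge p'\}$. These are closed by Cauchy stability, and have empty interior by the preceding paragraph. Together with Lemma 7, this establishes our main result.

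THEOREM 7.1. *There is an absolute constant $\alpha_0>0$ such that the following hold in $X^\alpha$ for every $\alpha\in(0,\alpha_0)$.*

(i) *The set $\mathcal D$ of data which form no singularity and the set $\mathcal T$ of data which form a trapped sphere are open, and their union is dense. Every datum in this union has complete future null infinity.*

(ii) *Through each $f\in\mathcal E$ passes an infinite-dimensional affine subspace $\Pi_f$ such that every other element of $\Pi_f$ forms an apparent horizon issuing from its first singularity. The subspaces belonging to distinct points of $\mathcal E$ are disjoint.*

(iii) *The exceptional set $\mathcal E$ is of first category.*

*The same statements hold in the intersection of $X^\alpha$ with the functions of bounded variation, under the sum of the two norms.*
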